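# When is an algebraic action with completely positive entropy Bernoulli?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudolph and Schmidt proved that algebraic $\mathbb Z^d$-actions with completely positive entropy are Bernoulli. It has been an open problem whether this holds for amenable groups. We prove that it holds for all polycyclic-by-finite groups and for many other amenable groups, and that it fails in general, for example for the lamplighter group. For a finitely generated metabelian group it holds exactly when the group is virtually torsion-free. We also show that, over every finitely generated amenable group that is not virtually cyclic, the harmonic model is Bernoulli and isomorphic to the wired spanning forest.

## 1. Introduction

An *algebraic action* of a countable group $\Gamma$ is an action by automorphisms of a compact metrizable abelian group, equipped with Haar measure. For amenable $\Gamma$, it has *completely positive entropy* (CPE) if every nontrivial factor has positive entropy. It is *Bernoulli* if it is measurably isomorphic to an i.i.d. process indexed by $\Gamma$. For $f\in\mathbb Z\Gamma$, the *principal* action is the action on the dual $X_f$ of $\mathbb Z\Gamma/\mathbb Z\Gamma f$.

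Bowen and Li [BL] showed that the harmonic model and the wired spanning forest of a residually finite group have the same entropy. Over $\mathbb Z^d$, $d\ge2$, this coincidence comes from an isomorphism, because both systems are Bernoulli. Extending this explanation leads to a basic question.

> Is every CPE algebraic action of a countably infinite amenable group Bernoulli?

**Previous results.** The answer is yes for $\mathbb Z$ (Lind [Lin] and Miles–Thomas [MT], following Katznelson) and for $\mathbb Z^d$ (Rudolph–Schmidt [RS]). Hayes [Hay] and Li–Liu [LL] state the general question as open. Lind and Schmidt [LS] note that no general criterion is known even for the Heisenberg group. These three papers prove the Bernoulli property for principal actions in which $f$ has a dominant coefficient and satisfies an orderability condition.

**New results.** Let $\mathcal P$ be the class of countable groups with a well-ordered ascending series $\Gamma_0\lhd\Gamma_1\lhd\cdots$, with unions at limit ordinals, in which $\Gamma_0$ is torsion-free abelian and each $\Gamma_{\alpha+1}/\Gamma_\alpha$ is infinite cyclic. It contains all poly-$\mathbb Z$ groups, the groups $BS(1,n)$ and $\mathbb Z\wr\mathbb Z$, and the countable free solvable groups.

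**Theorem A.** *Let $\Gamma$ be an infinite group with a finite-index subgroup in $\mathcal P$, for instance any infinite polycyclic-by-finite group. An algebraic action of $\Gamma$ is Bernoulli if and only if it has CPE.*

No expansiveness, finite generation or finite entropy is assumed.

**Theorem B.** *Let $\Gamma$ be a countable amenable group containing $\bigoplus_{\mathbb N}\mathbb Z/p$ for some prime $p$. There is a closed shift-invariant subspace of $\mathbb F_p^\Gamma$ whose Haar measure has CPE but is not a factor of any Bernoulli shift.*

Taking the product with a full shift gives an essentially free example.

**Corollary C.** *Let $\Gamma$ be an infinite finitely generated metabelian group. All CPE algebraic actions of $\Gamma$ are Bernoulli if and only if $\Gamma$ is virtually torsion-free.*

Following [BL], call $f\in\mathbb Z\Gamma$ *well-balanced* if $f=f^*$, $\sum_s f_s=0$, $f_s\le0$ for $s\ne1$, and the support of $f$ generates $\Gamma$. Then $X_f$ is called a *harmonic model*.

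**Theorem D.** *Let $\Gamma$ be any countably infinite amenable group and $f\in\mathbb Z\Gamma$.*

1. *If $uf=1$ for some $u\in\ell^2(\Gamma)$, then $X_f$ is Bernoulli. In particular, every expansive principal action is Bernoulli.*
2. *If $f$ is well-balanced and $\Gamma$ is not virtually cyclic, then $X_f$ is Bernoulli and is isomorphic to the wired spanning forest of the Cayley graph defined by $f$.*

For $\Gamma=\mathbb Z$ the harmonic model is not ergodic [BL, §4]. We do not decide whether Theorem A extends to all torsion-free amenable groups.

**Method.** As in [RS], we prove Theorem A by showing that wide parallel strips are almost independent. The mechanism is different. If they are not, the lattice of relations between the strips contains a sublattice of small covolume. This step needs a dimension-free covering bound, which follows from work of Regev and Stephens-Davidowitz [RSD] and the solution of the slicing problem [KL]. Translating that sublattice across the gap between strips produces a nontrivial algebraic factor of arbitrarily small entropy. An entropy gap, proved without Lehmer's conjecture, rules this out.

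## 2. Preliminaries

Groups are countable and amenable, modules are countable left modules, and $\mathbb T=\mathbb R/\mathbb Z$. Følner sequences are right Følner: $|F_ng\,\triangle\,F_n|=o(|F_n|)$.

For a $\mathbb Z\Gamma$-module $M$, let $h(M)=h_\Gamma(M)$ be the entropy of the action on $\widehat M$. Haar entropy and topological entropy agree [De]. For the trivial group, $h(M)=\log|M|$. We use the following facts.

**(E1)** Entropy is additive in short exact sequences [Li] and continuous under increasing unions of modules.

**(E2)** For $H\le\Gamma$, we have $h_\Gamma(\mathbb Z\Gamma\otimes_{\mathbb ZH}W)=h_H(W)$ [DZ]. Induction of modules is dual to co-induction of actions, and co-induction preserves the Bernoulli property. If $H$ has finite index, then $h_H(M)=[\Gamma:H]\,h_\Gamma(M)$.

**(E3)** The action on $\widehat M$ has CPE if and only if every nonzero submodule of $M$ has positive entropy [CL, §8]. We then call $M$ CPE. This property passes to submodules. It also passes to subgroups $H$, since (E1) and (E2) give $h_H(W)\ge h_\Gamma(\mathbb Z\Gamma W)$ for each $H$-submodule $W$.

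**(E4)** Let $\Gamma\in\mathcal P$ and $R=\mathbb Z\Gamma$. Then $\Gamma$ is amenable and locally indicable, so $\mathbb C\Gamma$ is a domain (Higman) and $R$ is an Ore domain (Tamari). Thus modules have an additive rank, and torsion elements form a submodule. Multiplication by a nonzero $a\in R$ on $\ell^2(\Gamma)$ is injective with dense range [El]. We have $h(R/Ra)<\infty$ [LT] and $h(R)=\infty$.

The torsion submodule of a finitely generated $R$-module embeds in a finitely generated torsion module: divide by a free submodule of maximal rank. In particular it has finite entropy.

From Ornstein–Weiss [OW] we use the following, for infinite $\Gamma$. Factors of Bernoulli actions are Bernoulli. So are $\bar d$-limits of finite-valued Bernoulli processes, and actions generated by an increasing sequence of Bernoulli factors. Bernoulli actions have CPE and are classified by entropy. Finally, by hyperfiniteness there are factor-of-i.i.d. partitions $\Pi_n$ of $\Gamma$ into finite cells such that any two given elements share a cell with probability tending to $1$.

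For a random process $z$ on $\Gamma$, define $z^{(n)}$ by sampling $\Pi_n$ and placing an independent copy of $z|_C$ on each cell $C$. If $z$ is stationary, then $z^{(n)}$ is a factor of i.i.d.

Let $\Gamma'\le\Gamma$ have finite index. For $\Gamma'$-stationary processes $x,y\in(\mathbb T^d)^\Gamma$, put
$$\bar d(x,y)=\inf\ \frac1{[\Gamma:\Gamma']}\sum_{\gamma\in\Gamma'\backslash\Gamma}\mathbb E|x_\gamma-y_\gamma|,$$
with the infimum over $\Gamma'$-stationary couplings.

**Lemma 2.1.** *Let $x\in(\mathbb T^d)^\Gamma$ be $\Gamma$-stationary. Suppose that for every $\varepsilon>0$ there are a finite-index subgroup $\Gamma'$ and a $\Gamma'$-factor of i.i.d. $y$ with $\bar d(x,y)<\varepsilon$. Then $x$ is Bernoulli.*

*Proof.* Write $y=\Phi(u)$ with $u$ i.i.d. on $\Gamma'$, and take $\Pi_n$ independent of $u$. For each cell $C$, let $u^C$ agree with $u$ on $C\cap\Gamma'$ and be freshly sampled elsewhere. Given $\Pi_n$, the $u^C$ are independent. Placing $\Phi(u^C)|_C$ on each $C$ therefore gives a copy of $y^{(n)}$. Approximating the coordinates of $\Phi$ by functions of finitely many variables shows that $\bar d(y,y^{(n)})\to0$.

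Applying the cell construction to a coupling of $x$ and $y$ gives $\bar d(x^{(n)},y^{(n)})<\varepsilon$. Hence $\bar d(x,x^{(n)})<3\varepsilon$ for large $n$. Averaging over $\Gamma/\Gamma'$ makes the coupling $\Gamma$-stationary.

So, for each finite partition of $\mathbb T^d$ whose boundaries are null for the law of $x_1$, the resulting finite-valued process is a $\bar d$-limit of Bernoulli processes. An increasing sequence of such partitions generates $x$. ∎

## 3. Proof of Theorem B

The notation of this section is local to it. The construction resembles concatenated codes and Vershik's nonstandard filtrations.

Put $n_0=1$, $r_j=n_{j-1}+j+1$ and $n_j=n_{j-1}r_j$. Let $G_j=\mathbb F_p^{r_j}$, $\Delta_j=G_1\times\dots\times G_j$ and $\Delta=\bigcup_j\Delta_j\cong\bigoplus_{\mathbb N}\mathbb Z/p$. Let $\mathcal F_j$ be the space of all functions $G_j\to\mathbb F_p$, and $V_j$ the subspace of linear functions. Starting from $C_0=0$ and $E_0=\mathbb F_p$, define spaces of functions on $\Delta_j$ by
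$$E_j=E_{j-1}\otimes V_j,\qquad C_j=(C_{j-1}\otimes\mathcal F_j)\oplus(E_{j-1}\otimes1),\qquad D_j=C_j\oplus E_j.$$
By induction, the sums are direct, $C_j$ and $D_j$ are translation invariant, and translations act trivially on $D_j/C_j$. Restriction maps $D_j$ into $D_{j-1}$, and $\dim E_j=n_j\le2^{-j}|\Delta_j|$. Set
$$X=\{x\in\mathbb F_p^\Delta:\ x|_{\Delta_j}\in D_j\text{ for all }j\}.$$
This is a closed invariant subspace. If $u\in D_j$, then $u\otimes1\in C_{j+1}$, and the extension of $u\otimes 1$ by zero lies in $X$. So $X$ projects onto $D_j$, and finitely supported points are dense in $X$.

Let $w_j(u)$ be the normalized Hamming distance from $u$ to $C_j$, and let $a_j$ be the mean of $w_j$ on $E_j$. Regard $e\in E_j$ as a linear map $G_j\to E_{j-1}$. By the definition of $C_j$,
$$w_j(e)=\min_{c\in E_{j-1}}\frac1{|G_j|}\sum_{g\in G_j}w_{j-1}(e(g)-c).$$
If $e$ is surjective, this equals $a_{j-1}$. A uniform $e$ fails to be surjective with probability at most $p^{n_{j-1}-r_j}\le2^{-j-1}$. Since $a_0=1-1/p$, we get $a_j\ge1/4$ for all $j$.

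Suppose that a Haar random $x\in X$ is a factor of i.i.d., and let $\varepsilon=1/20$. Approximate the factor map by a block map. This gives $k$ and a process $y$, independent across the cosets of $\Delta_k$, with $\mathbb P(x_\gamma\ne y_\gamma)\le\varepsilon$ for all $\gamma$.

Restrict both processes to $\Delta_j$, with $j>k$. For each $e\in E_j$,
$$\mathbb E\,w_j(y-e)\ge\mathbb E\,w_j(x-e)-\varepsilon=a_j-\varepsilon.$$
By McDiarmid's inequality and a union bound, $w_j(y-e)\ge1/4-2\varepsilon$ for all $e\in E_j$, except with probability at most
$$p^{n_j}\exp\big(-2\varepsilon^2|\Delta_j|/|\Delta_k|\big),$$
which tends to $0$. So the expected distance from $y$ to $D_j$ is at least $1/4-2\varepsilon-o(1)$. But it is at most $\varepsilon$, because $x\in D_j$. This contradiction shows that $X$ is not a factor of i.i.d.

For $\Gamma\ge\Delta$, take the co-induced subspace $X^{\Gamma/\Delta}\subset\mathbb F_p^\Gamma$. It is expansive and its finitely supported points are dense, so it has CPE by [CL, §§7–8]. If it were a factor of i.i.d., so would be its restriction to $\Delta$, and hence so would $X$. ∎

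## 4. Euclidean groups

This section is a form of the Harder–Narasimhan theory of Stuhler and Grayson [Gr], with torsion allowed.

A *Euclidean group* is a finitely generated abelian group $\Lambda$ with an inner product on $\Lambda\otimes\mathbb R$. Subgroups carry the restricted norm and quotients the quotient norm. Put
$$\deg\Lambda=\log|\Lambda_{\rm tors}|-\log\operatorname{covol}(\Lambda/\Lambda_{\rm tors}).$$
Then $\deg\Lambda=\deg\Lambda'+\deg(\Lambda/\Lambda')$ for every subgroup $\Lambda'$. A group isomorphism $\Lambda_1\to\Lambda_2$ of operator norm at most $b$ gives
$$\deg\Lambda_1\le\deg\Lambda_2+(\operatorname{rank}\Lambda_2)\log b.\tag{4.1}$$

A *contraction* is a homomorphism of norm at most $1$. Call $\Lambda$ *positive* if all its quotients have nonnegative degree. Equivalently, $\deg\Lambda'\le\deg\Lambda$ for every subgroup $\Lambda'$.

**Lemma 4.1.**

1. *The image of a positive group under a contraction is positive.*
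2. *Extensions of positive groups and sums of positive subgroups are positive. So is any group generated by elements of norm at most $1$.*
3. *Every $\Lambda$ has a largest positive subgroup $\Lambda^+$, and it maximizes the degree among subgroups.*

*Proof.* (1) Each quotient of the image receives a bijective contraction from a quotient of the source. Apply (4.1).

(2) Suppose $\Lambda'$ and $\Lambda/\Lambda'$ are positive. In any quotient of $\Lambda$, the image of $\Lambda'$ is positive by (1), and its cokernel is a quotient of $\Lambda/\Lambda'$. So the degree is nonnegative. For sums, $(\Lambda_1+\Lambda_2)/\Lambda_1$ is a contractive image of $\Lambda_2$. A cyclic group with a generator of norm at most $1$ is clearly positive.

(3) The sum $\Lambda^+$ of all positive subgroups is a finite sum, so it is positive. A subgroup of maximal degree exists, since exterior powers of a lattice are discrete. Such a subgroup is positive, so it lies in $\Lambda^+$ and has degree at most $\deg\Lambda^+$. ∎

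A lattice is *stable* if it has covolume $1$ and all its sublattices have covolume at least $1$. Regev and Stephens-Davidowitz [RSD, §6] proved that a stable lattice of rank $n$ has covering radius $O(\mathsf L_n\sqrt n)$. Here $\mathsf L_n$ is the largest isotropic constant of a symmetric convex body of dimension at most $n$. Klartag and Lehec [KL], using a bound of Guan, proved that $\mathsf L_n$ is bounded. Hence there is an absolute constant $C_0$ such that *every stable lattice of rank $n$ has covering radius at most $C_0\sqrt n$.*

**Lemma 4.2.** *If $\Lambda^+=0$, then every character $\Lambda\to\mathbb T$ lifts to a homomorphism $\Lambda\to\mathbb R$ of norm at most $C_0\sqrt{\operatorname{rank}\Lambda}$.*

*Proof.* The group $\Lambda$ is a lattice, and all its sublattices have covolume at least $1$. So the successive quotients of its canonical filtration [Gr; RSD, §2] are stable lattices scaled by factors at least $1$. Duals of stable lattices are stable. Thus $\Lambda^*$ is filtered by stable lattices scaled by factors at most $1$.

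The squared covering radius is subadditive in such a filtration: approximate first in the quotient and then in the sublattice. So $\Lambda^*$ has covering radius at most $C_0\sqrt{\operatorname{rank}\Lambda}$, which is the assertion. ∎

**Lemma 4.3.** *Let $M$ be a $\mathbb Z\Gamma$-module, $m\in M$, and $(K_n)$ a Følner sequence. Let $\Lambda_n$ be Euclidean groups of rank $o(|K_n|)$, generated by elements $v_\gamma$, $\gamma\in K_n$, of norm at most a fixed $b\ge1$. Suppose that $v_\gamma\mapsto\gamma m$ defines a homomorphism $\Lambda_n\to M$. Then*
$$\liminf_n\frac{\deg\Lambda_n}{|K_n|}\ge h(\mathbb Z\Gamma m).$$

*Proof.* Drop the index $n$ and let $k=\operatorname{rank}\Lambda$. The generators embed $Y=\widehat\Lambda$ in $\mathbb T^K$. If $J\subset K$ indexes $k$ independent generators, the projection $Y\to\mathbb T^J$ has fibres of size
$$[\Lambda:\langle v_\gamma:\gamma\in J\rangle]\le b^k\exp(\deg\Lambda),$$
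by Hadamard's inequality.

Cut $\mathbb T^K$ by a generically translated grid of mesh $1/q$. By genericity, the grid hyperplanes through any point of $Y$ correspond to independent generators. Each piece of $Y$ lifts to a bounded convex $k$-dimensional polytope, so it has a vertex. Each vertex belongs to at most $2^k$ pieces. Therefore $Y$ is covered by at most
$$\binom{|K|}{k}(2qb)^k\exp(\deg\Lambda)=\exp\big(\deg\Lambda+o(|K|)\big)$$
cubes of side $1/q$.

The dual of $\mathbb Z\Gamma m$ is a closed invariant subgroup of $\mathbb T^\Gamma$ whose projection to $\mathbb T^K$ lies in $Y$. Its topological entropy is the supremum over $q$ of the growth rates of the covering numbers of these projections. ∎

## 5. An entropy gap

Let $\ell(M)$ be the supremum of the lengths $k$ of chains of submodules $W_0\subset\dots\subset W_k\subset M$ with $h(W_i/W_{i-1})>0$ for all $i$. By (E1), $\ell$ does not increase on passing to subquotients, and it is subadditive in extensions. Write $\ell_\Gamma(f)=\ell(\mathbb Z\Gamma/\mathbb Z\Gamma f)$.

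**Proposition 5.1.** *Let $\Gamma\in\mathcal P$ and let $M$ be a finitely generated $\mathbb Z\Gamma$-module. Then $\ell$ is finite on the torsion submodule of $M$. If $M$ is CPE, there is $h_0>0$ such that every nonzero submodule has entropy at least $h_0$.*

*Proof.* The first assertion implies the second. Indeed, suppose that nonzero submodules $W_i$ satisfy $\sum_i h(W_i)<\infty$. They are torsion by (E4). The modules $\sum_{i\ge k}W_i$ have positive entropies tending to $0$, so $\ell$ is infinite on the torsion submodule.

By (E4), it remains to show that $\ell_\Gamma(f)<\infty$ for $f\ne0$. All groups below lie in $\mathcal P$.

*Step 1: unions.* If $\Gamma$ is an increasing union of subgroups $\Gamma_i$ containing the support of $f$, then
$$\ell_\Gamma(f)\le\sup_i\ell_{\Gamma_i}(f).\tag{5.1}$$
Indeed, $\mathbb Z\Gamma/\mathbb Z\Gamma f$ is induced from $M_i=\mathbb Z\Gamma_i/\mathbb Z\Gamma_if$. For any submodule $W$, the modules induced from $W\cap M_i$ increase to $W$. So $h_{\Gamma_i}(W\cap M_i)\to h_\Gamma(W)$, and (5.1) follows.

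*Step 2: cyclic extensions.* Let $\Gamma=H\rtimes\langle t\rangle$, $A=\mathbb ZH$ and $R=\mathbb Z\Gamma$. After multiplying on the left by a power of $t$, write $f=\sum_{j=0}^ka_jt^{-j}$ with $a_j\in A$ and $a_0,a_k\ne0$. We claim that
$$\ell_\Gamma(f)\le k+\ell_H(a_0).\tag{5.2}$$

Let $M_n$ be the image of $\sum_{j=0}^nAt^{-j}$ in $R/Rf$. Since $A$ is a domain, the relations of $M_n$ are the $gf$ with $g\in\sum_{j=0}^{n-k}At^{-j}$. So for $n\ge k$ we have $\operatorname{rank}_AM_n=k$ and $M_n/t^{-1}M_{n-1}=A/Aa_0$. In particular $\operatorname{rank}_A(R/Rf)=k$.

For an $R$-submodule $W$, let $Q_n(W)$ be the image of $W\cap M_n$ in $A/Aa_0$. These images increase to a module $Q(W)$. To prove (5.2), it suffices to show that $h_\Gamma(W/W')=0$ whenever $W'\subset W$ have the same $A$-rank and $h_H(Q(W'))=h_H(Q(W))$.

Put $E_n=(W\cap M_n)/(W'\cap M_n)\subset W/W'$. This is a torsion submodule of a finitely generated $A$-module, so $h_H(E_n)<\infty$. For $n>k$ there is an exact sequence
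$$0\to t^{-1}E_{n-1}\to E_n\to Q_n(W)/Q_n(W')\to0.$$
The entropy of the last term tends to $0$ by (E1). Hence $h_H(E_n)=o(n)$.

For fixed $c$, the module generated by $E_{n+c}$ under $H\rtimes\langle t^n\rangle$ contains $RE_c$. By (E2), $n\,h_\Gamma(RE_c)\le h_H(E_{n+c})=o(n)$. So $h_\Gamma(RE_c)=0$. These modules increase to $W/W'$, which proves (5.2).

*Step 3: torsion-free abelian groups.* Let $f$ be supported in a subgroup $\Lambda\cong\mathbb Z^d$. We may assume that $f$ is irreducible in $\mathbb Z\Lambda$. By (5.1), we need a bound on $\ell_{\Gamma'}(f)$ that is uniform over finitely generated $\Gamma'\supset\Lambda$.

If $g$ is irreducible in $\mathbb Z\Gamma'$, every nonzero ideal of the domain $\mathbb Z\Gamma'/(g)$ contains a copy of that domain and so has full entropy. Thus $\ell_{\Gamma'}(g)\le1$, and $\ell_{\Gamma'}(f)$ is at most the number of irreducible factors of $f$ in $\mathbb Z\Gamma'$. Write $\Gamma'=\Lambda'\times\mathbb Z^j$ with $\Lambda\subset\Lambda'\subset\Lambda^{1/n}$. The number of factors is then at most the number in $\mathbb Z[\Lambda^{1/n}]$.

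If $f$ is a rational prime up to a unit, this number is $1$. If $f$ divides $\lambda-1$ for some $\lambda\in\Lambda\setminus\{1\}$, then $\ell_{\Gamma'}(f)=0$ by (E1) and (E2). Otherwise $\Lambda$ embeds in $K^\times$, where $K=\operatorname{Frac}(\mathbb Z\Lambda/(f))$ has characteristic zero. The factors of $f$ are then distinct and correspond to the field factors of the étale algebra $K\otimes_{\mathbb Z\Lambda}\mathbb Z[\Lambda^{1/n}]$, which has dimension $n^d$.

We finish with classical Kummer theory. The group $\{z\in K^\times:z^m\in\Lambda\text{ for some }m\ge1\}$ consists of units of the normalization of $\mathbb Z\Lambda/(f)$, so it is finitely generated [La, Ch. 2]. Let $c$ be the index of $\Lambda$ in it, and $w$ the number of roots of unity in $K$.

If $x\in\Lambda$ is an $n$th power in $K(\mu_n)$, then $x^w$ is an $n$th power in $K$. This is because Sah's lemma shows that $w$ kills $H^1(\operatorname{Gal}(K(\mu_n)/K),\mu_n)$. Hence $x^{wc}\in\Lambda^n$. Each field factor therefore has degree at least
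$$[\Lambda:\Lambda\cap K(\mu_n)^{\times n}]\ge n^d/(wc)^d.$$
So there are at most $(wc)^d$ factors.

*Step 4.* Now induct along the series defining $\Gamma\in\mathcal P$. By (5.1) and the case $k=0$ of (5.2), $\ell_{\Gamma_\beta}(f)\le\ell_{\Gamma_\alpha}(f)$ whenever $f\in\mathbb Z\Gamma_\alpha$ and $\alpha\le\beta$. This gives finiteness at limit stages. Step 3 treats $\Gamma_0$, and (5.2) treats successor stages. ∎

## 6. Positive relations do not cross wide gaps

Let $\Gamma=H\rtimes\langle t\rangle$, with $H,\Gamma\in\mathcal P$. Put $A=\mathbb ZH$ and $R=\mathbb Z\Gamma$. Let $M=R^d/L$ be CPE, and take $h_0\in(0,1]$ from Proposition 5.1.

For $F\subset H$ and an interval $I\subset\mathbb Z$, write $F[I]=\{ht^j:h\in F,\ j\in I\}$, and abbreviate $F[[a,b)]$ to $F[a,b)$. The cosets $Ht^j$ are called *layers*. For $S\subset\Gamma$, let $L_S$ consist of the elements of $L$ supported in $S$.

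Give $R^d$ the norm $\|v\|=\eta|v|_2$, where $0<\eta<1$. For finite $S$, the group $L_S$ is Euclidean, and we write $L_S^+=(L_S)^+$. These groups increase with $S$ and satisfy $\gamma L_S^+=L_{\gamma S}^+$. For infinite $S$, let $L_S^+$ be the union over finite subsets.

Let $c_n=\operatorname{rank}_AL_{H[0,n)}$. The submodule $L_{H[0,n)}+L_{H[1,n+1)}$ of $L_{H[0,n+1)}$ has rank $2c_n-c_{n-1}$. So the integers $c_{n+1}-c_n\in[0,d]$ are nondecreasing. Choose $r\ge1$ such that they are constant for $n\ge r-1$. Then
$$c_{a+b}-c_a-c_b\le dr.\tag{6.1}$$

**Lemma 6.1.** *There is $\eta_0\in(0,1)$ such that the following hold for all $\eta\le\eta_0$ and all finite intervals $I$ with $|I|\ge r$.*

1. *$L^+_{H[I]}=L_{H[I]}$.*
2. *$\operatorname{rank}L^+_{F[I]}=(c_{|I|}+o(1))|F|$ along Følner sets $F\subset H$.*

*Proof.* Choose a maximal $A$-independent subset of $L_{H[0,r)}$, and choose $\eta_0$ so that its elements have norm at most $1$. By the choice of $r$ and induction on $|I|$, their translates supported in $H[I]$ generate a submodule of full rank in $L_{H[I]}$. So for each $v\in L_{H[I]}$ there is a nonzero $a\in A$ with $av\in L^+_{H[I]}$.

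By (E4), choose $b\in\mathbb RH$ with $|ba-1|_2$ so small that $\|bav-v\|\le1$. For a large finite $S\subset H[I]$, the vector $bav$ lies in the real span of $L_S^+$. So $(L_S^++\mathbb Zv)/L_S^+$ has a generator of norm at most $1$. Lemma 4.1 gives $v\in L_S^+$, proving (1).

For (2), put $c=c_{|I|}$. Among the $d|I|$ standard basis vectors located at $t^j$, $j\in I$, there are $d|I|-c$ that are $A$-independent modulo $L$. Their $F$-translates show that $\operatorname{rank}L_{F[I]}\le c|F|$. Conversely, by (1), some $L^+_{F_0[I]}$ with $F_0$ finite contains $c$ elements that are $A$-independent. Translate them by all $h$ with $hF_0\subset F$ to get the lower bound. ∎

Fix $\eta\le\eta_0$. For finite $S$ put $\varphi(S)=\deg L_S^+$. Integer lattices have standard covolume at least $1$, so
$$0\le\varphi(S)\le d|S|\log(1/\eta).$$
For subgroups $B,B'$ of a Euclidean group, $B/(B\cap B')\to(B+B')/B'$ is a bijective contraction. By (4.1) and Lemma 4.1(3), it follows that
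$$\varphi(S)+\varphi(T)\le\varphi(S\cup T)+\varphi(S\cap T).\tag{6.2}$$

Thus $d|S|\log(1/\eta)-\varphi(S)$ is nonnegative, left invariant and subadditive. By the Ornstein–Weiss lemma, the limit
$$\varphi_n=\lim_F\varphi(F[a,a+n))/|F|$$
exists along Følner sets of $H$. It does not depend on $a$, since conjugation by $t$ preserves Følner sequences. By (6.2), $\varphi_n$ is convex in $n$, so its increments increase to a finite limit $s$. Put $\delta_N=sN-\varphi_N$. Then
$$\delta_N=o(N),\qquad \varphi_{N+N'}-\varphi_N-\varphi_{N'}\le\delta_N\quad\text{for all }N'.\tag{6.3}$$

**Proposition 6.2.** *Suppose that $N\ge r$, $1\le G\le N$, and*
$$h_0G>\delta_N+dr(1+\log G).\tag{6.4}$$
*Let $S\subset H[0,N-G)$ and $T\subset H[N,\infty)$ be finite. Then $v|_S\in L$ for every $v\in L^+_{S\cup T}$.*

*Proof.* For disjoint finite sets $S',T'$ define
$$J(S',T')=L^+_{S'\cup T'}\big/\big(L^+_{S'}\oplus L^+_{T'}\big).$$
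This group is positive, of degree $\varphi(S'\cup T')-\varphi(S')-\varphi(T')$. The rule $v\mapsto v|_{S'}+L$ defines a homomorphism $\psi:J(S',T')\to M$. Enlarging $S'$ and $T'$ disjointly gives a contraction compatible with $\psi$. Translation by $\gamma$ is an isometry onto $J(\gamma S',\gamma T')$, and $\psi\gamma=\gamma\psi$.

Suppose that $m=\psi(w)\ne0$ for some $w\in J(S,T)$. We will contradict (6.4).

*Step 1: a function of finite sets.* For finite $K\subset\Gamma$, let $K_j=K\cap Ht^j$, and form the orthogonal sum
$$P_K=\bigoplus_jJ(K_jS,K_jT).$$
It is positive. Summing the maps $\psi$ gives $\psi:P_K\to M$. For $\gamma\in K$, let $w_\gamma\in P_K$ be the image of $\gamma w$. Then $\|w_\gamma\|\le\|w\|$ and $\psi(w_\gamma)=\gamma m$.

Write $\deg'=\deg+\operatorname{rank}$. This is the degree after multiplying the norm by $\exp(-1)$. Let $B_K$ be the largest subgroup of $\ker\psi\subset P_K$ that is positive for this smaller norm. By Lemma 4.1(3),
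$$\sigma(K):=\deg'(P_K/B_K)=\min_{B\subset\ker\psi}\deg'(P_K/B).$$
The function $\sigma$ is left invariant. It is subadditive for sets that lie in disjoint collections of layers, because then $P_{K\cup K'}=P_K\oplus P_{K'}$. Also, if $gK\subset K'$, the natural contraction $P_K\to P_{K'}$ sends $w_\gamma$ to $w_{g\gamma}$ and maps $B_K$ into $B_{K'}$.

*Step 2: along every Følner sequence in $\Gamma$,*
$$\liminf\sigma(K)/|K|\ge h_0.\tag{6.5}$$
Let $\Lambda_K\subset P_K/B_K$ be the subgroup generated by the $w_\gamma$. Since $P_K/B_K$ is positive,
$$\sigma(K)\ge\max(\operatorname{rank}\Lambda_K,\ \deg\Lambda_K).$$
If $\operatorname{rank}\Lambda_K=|K|$ for every $K$, then (6.5) follows from $h_0\le1$.

Otherwise there are a finite $K_*$ and a nonzero $a=\sum_{\gamma\in K_*}a_\gamma\gamma\in R$ with $\sum a_\gamma w_\gamma\in B_{K_*}$. Whenever $gK_*\subset K$, the translate $ga$ is a relation among the generators of $\Lambda_K$. These relations are linearly independent because $R$ is a domain, and there are $(1-o(1))|K|$ of them. So $\operatorname{rank}\Lambda_K=o(|K|)$. Lemma 4.3 now gives
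$$\liminf\deg\Lambda_K/|K|\ge h(Rm)\ge h_0.$$

*Step 3: a lower bound on $G$ layers.* Choose $F_n\subset H$ so invariant that $F_n[0,nG)$ is a Følner sequence in $\Gamma$, and that the conjugates $F_{n,i}=t^{-iG}F_nt^{iG}$ are Følner in $H$ uniformly in $0\le i<n$. We have
$$F_n[0,nG)=\bigsqcup_{i<n}t^{iG}\,F_{n,i}[0,G).$$
By subadditivity and (6.5), we can select one conjugate for each $n$ to obtain a Følner sequence $F$ in $H$ with
$$\sigma(F[0,G))\ge(h_0G-o(1))|F|.\tag{6.6}$$

*Step 4: an upper bound on $G$ layers.* Choose $N'\ge r$ and a finite $F_0\subset H$ such that
$$t^jS\subset F_0[0,N),\qquad t^jT\subset F_0[N,N+N')\qquad(0\le j<G).$$
This is possible because of the gap between $S$ and $T$. The sets $F'=FF_0$ are Følner, and $|F'|\sim|F|$. Put $J=J(F'[0,N),F'[N,N+N'))$. By (6.3), Lemma 6.1(2) and (6.1),
$$\deg J\le(\delta_N+o(1))|F|,\qquad\operatorname{rank}J\le(dr+o(1))|F|.$$

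Let $K=F[0,G)$. Each of the $G$ summands of $P_K$ maps contractively to $J$. The sum $\theta:P_K\to J$ has norm at most $\sqrt G$ and is compatible with $\psi$, so $\ker\theta\subset\ker\psi$. Since $J$ is positive, $\deg\theta(P_K)\le\deg J$. By (4.1),
$$\sigma(K)\le\deg'(P_K/\ker\theta)\le\deg J+\big(1+\tfrac12\log G\big)\operatorname{rank}J.$$
Together with (6.6), this contradicts (6.4). ∎

## 7. Proof of Theorem A and Corollary C

Call a group *good* if all its CPE algebraic actions are Bernoulli. The trivial group is good. By the theorem on increasing unions of Bernoulli factors, it suffices to test finitely generated modules.

**Proposition 7.1.** *If $H$ and $\Gamma=H\rtimes\langle t\rangle$ lie in $\mathcal P$ and $H$ is good, then $\Gamma$ is good.*

*Proof.* Keep the notation of §6, and let $x$ be Haar random in $X=\widehat M\subset(\mathbb T^d)^\Gamma$. Fix $\varepsilon\in(0,1/2)$ and $\eta\le\min(\eta_0,\varepsilon)$. By (6.3), we can choose $N$ so large that $G=\lfloor\varepsilon N\rfloor$ satisfies (6.4) and $N-G\ge r$. Define the strips
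$$U_k=H[kN,\,kN+N-G),\qquad U=\bigcup_{k\in\mathbb Z}U_k.$$
For finite $S\subset U$, write $S_k=S\cap U_k$.

We first show that
$$L_S^+\subset\bigoplus_kL_{S_k}.\tag{7.1}$$
Let $k$ be least with $S_k\ne\emptyset$. By Proposition 6.2, translated by $t^{kN}$, every $v\in L_S^+$ has $v|_{S_k}\in L$. So restriction to $S\setminus S_k$ is a contraction from $L_S^+$ into $L_{S\setminus S_k}$, and its image lies in $L^+_{S\setminus S_k}$. Induction on the number of strips proves (7.1).

Next let $Q=L_S/\bigoplus_kL_{S_k}$. We claim that $Q^+=0$. Let $B\subset L_S$ be the preimage of $Q^+$. By Lemma 6.1(1), there is a finite $S'$ with $S\subset S'\subset U$ and $L_{S_k}\subset L^+_{S'_k}$ for all $k$. The group $B'=\bigoplus_kL^+_{S'_k}$ is positive, and $(B+B')/B'$ is a contractive image of $Q^+$. So $B+B'$ is positive and lies in $L^+_{S'}$. Applying (7.1) to $S'$ gives $B\subset\bigoplus_kL_{S_k}$, as claimed.

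Let $X_S$ be the projection of $X$ to $(\mathbb T^d)^S$, and let $Y_S=\prod_kX_{S_k}$. Their annihilators are $L_S$ and $\bigoplus_kL_{S_k}$. So each $y\in Y_S$ defines a character of $Q$. Lift it by Lemma 4.2, and extend the lift by zero on the orthogonal complement of $L_S$. Since $\|\cdot\|=\eta|\cdot|_2$, we obtain $z(y)\in(\mathbb R^d)^S$ with
$$y-z(y)\in X_S,\qquad|z(y)|_2\le C_0\eta\sqrt{d|S|}.$$
Choose $z$ measurably. Take independent Haar random elements $y\in Y_S$ and $x'\in X_S$. Then $(y-z(y)+x',\,y+x')$ couples the Haar measures of $X_S$ and $Y_S$, with mean distance per site at most $C_0\eta\sqrt d$.

Let $\tilde y$ be the process that consists of independent copies of $x|_{U_k}$ on the strips and is zero elsewhere. It is stationary under $\Gamma'=H\rtimes\langle t^N\rangle$, and it is co-induced from the $H$-process $x|_{U_0}$. That process is dual to an $A$-submodule of $M$. It has CPE by (E3), so it is Bernoulli. Hence $\tilde y$ is Bernoulli for $\Gamma'$.

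Now take $S=U\cap\Phi\{1,t,\dots,t^{N-1}\}$, where $\Phi$ runs through a Følner sequence of $\Gamma'$. Extend each finite coupling to a coupling of $x$ and $\tilde y$, average its translates by $\Phi^{-1}$, and pass to a weak limit. The limit is $\Gamma'$-stationary and shows that
$$\bar d(x,\tilde y)\le\sqrt d\,(C_0\eta+G/N)\le\sqrt d\,(C_0+1)\varepsilon.$$
Lemma 2.1 completes the proof. ∎

**Proposition 7.2.** *If $\Gamma\in\mathcal P$ is an increasing union of good subgroups $\Gamma_i$, then $\Gamma$ is good.*

*Proof.* Let $R=\mathbb Z\Gamma$ and let $M=R^d/L$ be CPE. Put $L_i=R\,(L\cap(\mathbb Z\Gamma_i)^d)$. These modules increase to $L$. Each $R^d/L_i$ is induced from a $\Gamma_i$-submodule of $M$. So its dual is Bernoulli, and in particular it is CPE.

The ranks of the $L_i$ stabilize, say from $i_0$ on, so $L/L_{i_0}$ is torsion. By Proposition 5.1, $\ell(L/L_{i_0})<\infty$. Hence there is $i$ with $h(L_j/L_i)=0$ for all $j\ge i$. As $R^d/L_i$ is CPE, this forces $L=L_i$. ∎

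*Proof of Theorem A.* By Proposition 7.1, each $\mathbb Z^k$ is good. By Proposition 7.2, so is each countable torsion-free abelian group. Transfinite induction with the two propositions then shows that every group in $\mathcal P$ is good. If $\Gamma$ has a good subgroup of finite index, (E3) and Lemma 2.1 show that $\Gamma$ is good. Conversely, Bernoulli actions have CPE. ∎

*Proof of Corollary C.* By P. Hall's theorems [Hal], $\Gamma$ is residually finite and $[\Gamma,\Gamma]$ is a Noetherian module over the abelianization. So the torsion subgroup $T$ of $[\Gamma,\Gamma]$ has finite exponent.

If $T$ is infinite, it contains $\bigoplus_{\mathbb N}\mathbb Z/p$ for some $p$. Then $\Gamma$ is not virtually torsion-free, and Theorem B applies.

If $T$ is finite, some finite-index subgroup meets $T$ trivially and has torsion-free image in the abelianization. This subgroup is torsion-free and lies in $\mathcal P$, so Theorem A applies. ∎

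## 8. Proof of Theorem D

Here $\Gamma$ is any countably infinite amenable group. The idea of convolving mean-zero noise with an $\ell^2$ inverse is due to Hayes [Hay]. We apply it to a randomized rounding of the defect of an approximate solution.

**Proposition 8.1.** *Suppose that right multiplication by $f\in\mathbb Z\Gamma$ is injective on $\ell^2(\Gamma)$. Let $\mathcal J=\mathbb Z\Gamma\cap\ell^2(\Gamma)f$. Then the action dual to $\mathcal J/\mathbb Z\Gamma f$ is Bernoulli.*

*Proof.* Let $x$ be Haar random in $X_f$, and regard $y=x^{(n)}$ from §2 as a random character of $\mathbb Z\Gamma$. The defect $y(\gamma f)$ vanishes when $\gamma\operatorname{supp}f$ lies in a single cell. So it is nonzero with probability $\rho_n\to0$.

Given $y$, choose independent mean-zero lifts $\xi_\gamma\in(-1,1)$ of these defects. For $g=uf\in\mathcal J$, put $z(g)=\sum_\gamma u_\gamma\xi_\gamma$. The sum converges in $L^2$, and $\mathbb E\,z(g)^2\le\rho_n|u|_2^2$. Almost surely, $y-z$ is a character of $\mathcal J$ that vanishes on $\mathbb Z\Gamma f$.

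Let $x'\in X_f$ be an independent Haar element. Then $y-z+x'$ is Haar distributed on the dual of $\mathcal J/\mathbb Z\Gamma f$. On the other hand, $y+x'$ has the law of $y$, because on each cell $y$ is Haar distributed on the projection of $X_f$. The whole construction is stationary.

Hence, for $g_1,\dots,g_d\in\mathcal J$, the process $\gamma\mapsto(x(\gamma g_i))_{i\le d}$ is within $O(\sqrt{\rho_n})$ of a factor of i.i.d. in the metric $\bar d$. Apply Lemma 2.1 and take increasing unions. ∎

*Proof of Theorem D(1).* If $uf=1$, right multiplication by $f$ has dense range. It is then injective, because the group von Neumann algebra is finite. Also $\mathcal J=\mathbb Z\Gamma$, so Proposition 8.1 applies. If $X_f$ is expansive, then $f$ is invertible in $\ell^1(\Gamma)$ [DS, Theorem 3.2].

*Proof of Theorem D(2).* The group $\Gamma$ is finitely generated, and $f$ is injective on $\ell^2(\Gamma)$ by the maximum principle. If $\Gamma$ is not virtually nilpotent, the theorems of Gromov and Varopoulos give $f$ an $\ell^2$ inverse [Hay, §3.1], and part (1) applies. Otherwise, by Theorem A, it suffices to show that $M=\mathbb Z\Gamma/\mathbb Z\Gamma f$ is CPE. There are two cases.

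*Case 1: $\Gamma$ is not virtually $\mathbb Z^2$.* Then the Green function $\omega=\lim_{\varepsilon\downarrow0}(f+\varepsilon)^{-1}$ is pointwise finite, $\omega f=1$, and $X_f$ is ergodic [BL, §4]. From $f=\frac12\sum_{s\ne1}|f_s|(s-1)^*(s-1)$ we get
$$|(s-1)(f+\varepsilon)^{-1}|_2^2\le2\omega_1\qquad(s\in\operatorname{supp}f).$$
So $(s-1)\omega\in\ell^2(\Gamma)$, and $\mathcal J$ contains the augmentation ideal $\mathcal I$. By Proposition 8.1, a zero-entropy submodule of $M$ meets $\mathcal I/\mathbb Z\Gamma f$ trivially. It therefore embeds in the trivial module $\mathbb Z$, and it vanishes by ergodicity.

*Case 2: $\Lambda\cong\mathbb Z^2$ has finite index $k$ in $\Gamma$.* Over $\mathbb Z\Lambda$, the module $M$ is the cokernel of a $k\times k$ matrix $D$. Suppose $\det D$ vanishes at a unitary character $\chi$ of $\Lambda$. Then there is a nonzero $f$-harmonic function $u$ on $\Gamma$ with $u(\lambda\gamma)=\chi(\lambda)u(\gamma)$. Its modulus attains a maximum, so $u$ is constant and $\chi$ is trivial.

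Thus $\det D$ is nonzero and has no generalized cyclotomic factor. By [LSW] (see [BL, Remark 4.2]), $\mathbb Z\Lambda/(\det D)$ is CPE. The adjugate matrix embeds $M$ in $(\mathbb Z\Lambda/(\det D))^k$. So $M$ is CPE over $\Lambda$, and hence over $\Gamma$ by (E2).

In all cases $X_f$ is Bernoulli. Its entropy is the logarithm of the Fuglede–Kadison determinant of $f$ [LT]. This equals the tree entropy [BL, Proposition 3.2], which is the entropy of the wired spanning forest [Ly]. The forest is Bernoulli by [LyT], so the Ornstein–Weiss isomorphism theorem finishes the proof. ∎
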